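\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{unremark}{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Symp}{\mathrm{Sp}}
\newcommand{\ot}{\otimes}

\begin{document}

\title{The algebraic identities of planar lattice models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The boundary correlations of the planar Ising and dimer models satisfy
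determinantal identities, whatever the couplings. We prove a converse. Take any
planar lattice model with finitely many states in which strands can be
reconnected by varying the couplings. We show that each component of the variety
of its boundary correlations is a product of projective spaces and of ordinary,
orthogonal and Lagrangian Grassmannians. Thus the only nonlinear identities are
those of products and those of free fermions.

In particular the number of independent correlations grows either quadratically
or exponentially. It is quadratic exactly when the model is a product of free
fermion models, and exactly when the correlations can be parametrized on the
rhombus tilings of a $2n$-gon. No free fermion factor occurs if the number of
states is odd, or if edges may cross.
\end{abstract}

\section{Introduction}

The Ising model and the dimer model on a planar graph can be solved even when
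every edge has its own coupling. What makes this possible is a large supply of
algebraic identities. If we fix the states on the boundary of a disk in all
possible ways we get exponentially many partition functions, but these are the
minors or Pfaffians of one matrix, and so they satisfy the Pl\"ucker or Wick
relations. Kenyon and Pemantle~\cite{KP} asked to what extent such identities
exhaust the relations among the correlations of a model with generic
interactions. Starting from a model that is known to be determinantal, they
described the relations among the relevant minors and placed a set of free
parameters on each rhombus tiling of a $2n$-gon.

We ask the same question about the boundary correlations of a model that is
\emph{not} assumed to be determinantal. A new family of identities would be a new
mechanism for solving planar models with arbitrary couplings. We show that, under
one mild hypothesis, there is none.

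A model, for us, is any collection of vertex weights on $q$ states. To each planar
network with $n$ external edges is attached the vector of its $q^n$ boundary
partition functions, and we study the Zariski closure of the set of all such
vectors. (If the weights lack mirror symmetry, we first discard the directions
that no network can detect.) The hypothesis is that the two noncrossing ways of
pairing four edges belong to one irreducible family of weights. For a spin model
this amounts to being able to delete and contract edges, and it holds automatically
for positive nearest neighbor interactions without duplicated states.

Our main result, Theorem~\ref{th:main} below, says that such a model has a finite
list of \emph{factors}, independent of $n$, and that each component of the closure
is a product of one variety for each factor. A factor is either \emph{linear},
contributing a projective space and hence no nonlinear identity, or
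\emph{fermionic}, contributing a Grassmannian of unitary, orthogonal or symplectic
type. The name is justified by Theorem~\ref{th:local}: a fermionic factor has a
fixed number $k$ of modes on each strand, and its transfer matrices multiply as
local $kn\times kn$ matrices.

There are several consequences. A model has either quadratically or exponentially
many independent correlations. The first case occurs exactly when all factors are
fermionic, and exactly when rhombus tilings carry a complete set of parameters.
For four-valent models it is also equivalent to a star-triangle relation for
generic weights. This is Theorem~\ref{th:tilings}. Fermionic factors require an
even number of states and are incompatible with crossings, so they are absent
from models on general graphs (Theorem~\ref{th:none}). For a positive spin model
in which $q$ is an odd prime there are no nonlinear identities at all
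(Theorem~\ref{th:prime}).

The fermionic examples are well understood. The Pfaffian identities for the Ising
model are in~\cite{GBK}. The spaces of boundary correlations were identified by
Postnikov~\cite{Post} for bipartite networks and by Galashin and
Pylyavskyy~\cite{GP} for the Ising model. Valiant's matchgates~\cite{Val} fill out
the spinor varieties~\cite{CG,LMN}. The categories of linear relations underlying
these examples were studied by Neretin~\cite{Ner}.

In the converse direction there are density theorems for particular families, such
as the Jones representations~\cite{FLW,Kup}, and a classification of the Lie
algebras generated by two-site Pauli operators on a chain~\cite{WKKB}. The closest
results concern computational complexity. Cai and Fu~\cite{CF} showed that
matchgates account for all the tractability that planarity adds to Boolean
constraint problems. Liu and Meng~\cite{LM}, and independently Cai and
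Tang~\cite{CT} in the positive definite case, showed that products of Ising models
play this role for nonnegative spin models. They find the product structure by
studying networks with two terminals. These papers do not determine the identities
among correlations, and our method is different.

The proof begins with a simple remark. A network and its mirror image together form
a transfer matrix of rank one, and this matrix is a limit of invertible transfer
matrices. It follows that the correlations form a homogeneous variety
(Section~\ref{sec:hom}). The same variety, read sideways, is a compactification
of the group of transfer matrices. Very few varieties are both
(Section~\ref{sec:comp}). In Section~\ref{sec:factors} we compare different
numbers of strands, and the last two sections contain the consequences.

\section{Networks and their correlations}\label{sec:def}

Fix $q\ge2$ and let $V=\C^q$. A \emph{model} is a set, possibly infinite, of
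tensors in the spaces $V^{\ot d}$. The entries of such a tensor are the weights of
a vertex of degree $d$, as a function of the states on its edges in cyclic order.
A \emph{network} is a plane graph in a rectangle, with $m$ edges ending on the
bottom side and $n$ on the top, in which each vertex is given a first edge and a
tensor of the model. Strands and loops without vertices are allowed. Summing over
the states of the internal edges gives the \emph{transfer matrix}
$V^{\ot m}\to V^{\ot n}$. When $m=0$ this is the vector of boundary partition
functions.

Call a linear combination $a$ of transfer matrices \emph{null} if $\tr(ba)=0$ for
every transfer matrix $b$ in the opposite direction. Products and tensor products
with a null element are null. Let $A(m,n)$ be the span of the transfer matrices
$V^{\ot m}\to V^{\ot n}$ modulo null elements. If the model is closed under mirror
reflection combined with complex conjugation then the span is closed under
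adjoints, so only $0$ is null and nothing has been discarded.

Let $X(m,n)\subseteq A(m,n)$ be the Zariski closure of the set of scalar multiples
of transfer matrices. Its ideal consists of the identities we wish to describe.
The cones $X(m,n)$ are closed under composition and tensor product, and bending
external edges identifies $X(m,n)$ linearly with $X(0,m+n)$. By a
\emph{component} we always mean a nonzero irreducible component.

Write $1_n$ for $n$ vertical strands, $c_n\in X(0,2n)$ for $n$ nested cups, and
$U_n=c_nc_n^\top\in X(2n,2n)$. We abbreviate $c=c_1$ and $U=U_1$. The two
noncrossing pairings of four points are $1_2$ and $U$.

\begin{definition}
A model is \emph{reconnectable} if $1_2$ and $U$ lie on a common component of
$X(2,2)$.
\end{definition}

A \emph{positive spin model} consists of the equality tensors of all degrees,
together with a set of symmetric $q\times q$ matrices with positive entries, at
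least one of which has no two proportional rows. Its networks are planar graphs with
spins on the vertices and interactions on the edges.

\begin{lemma}\label{lem:spin}
In a positive spin model the all-ones matrix $J$ lies on the component of $X(1,1)$
through the identity $I$, and the model is reconnectable.
\end{lemma}

\begin{proof}
The invertible elements of $X(1,1)$ form an algebraic group, so just one component
passes through $I$. We use twice that a sum $\sum\gamma_j a_j^s$ with $a_j>0$
which vanishes for all positive integers $s$ vanishes for all real $s$.

Let $\Lambda$ be an interaction with no two proportional rows. Then $\Lambda^2$ is
the Gram matrix of these rows, so a high entrywise power $P$ of $\Lambda^2$ is
invertible. Parallel edges show that the entrywise power $P^{\circ s}$ is in
$X(1,1)$ for integers $s\ge1$, hence for all real $s$. For $s$ outside a discrete
set $Q_s=(P^{\circ s})^2$ is positive definite. Edges in series then show that all
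real matrix powers of $Q_s$ are in $X(1,1)$, so $Q_s$ is on the component through
$I$. So is the limit $Q_0=qJ$.

Now put four spins at the corners of a square, each with an external edge. Placing
$I$ on the vertical sides and $J$ on the horizontal sides gives $1_2$, and the
opposite choice gives $U$.
\end{proof}

On a projective space or a Grassmannian, $\OO(1)$ denotes the ample generator of
the Picard group. In the orthogonal case this gives the spinor embedding, whose
coordinates are Pfaffians.

\begin{theorem}\label{th:main}
To a reconnectable model are associated factors $i=1,\dots,r$, with $r\ge1$. Each
has a multiplicity $m_i\ge1$, one of the four types below, and, unless it is linear,
an integer $k_i\ge1$. For every $n\ge2$ the space $A(0,n)$ is the direct sum of
the spans of the components of $X(0,n)$. For each component $Z$,
$$\PP(Z)\cong Z^1\times\dots\times Z^r,$$
embedded in its span by the complete linear system $\OO(m_1,\dots,m_r)$. According
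to the type of $i$, the variety $Z^i$ is
\begin{enumerate}[(i)]
\item \emph{(linear)} a projective space;
\item \emph{(unitary)} a Grassmannian of subspaces of $\C^{k_in}$;
\item \emph{(orthogonal)} a connected component of the variety of maximal isotropic
subspaces for a nondegenerate quadratic form on $\C^{k_in}$;
\item \emph{(symplectic)} the variety of Lagrangian subspaces of $\C^{k_in}$.
\end{enumerate}
The ideal of $X(0,n)$ in the coordinate ring of $A(0,n)$ is generated by quadrics.
\end{theorem}

We call the last three types \emph{fermionic}. The proof occupies the next three
sections.

\begin{example}
The zero-field Ising model has one factor, orthogonal with $k=2$. So do
matchgates, where the two components are the two parities. The free fermion
six-vertex model has one unitary factor with $k=1$. With $2n$ external edges it
gives $\Gr(n,2n)$, whose coordinates are the minors of an $n\times n$ matrix, as
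in~\cite{KP}. Two Ising models with independent couplings have $r=2$. Two Ising
models with the same couplings have $r=1$ and $m_1=2$.
\end{example}

\begin{unremark}
The hypothesis cannot be dropped. For the model consisting of the equality
tensors and the vectors $(1,t^2,t^3)$, the variety $\PP(X(0,n))$ has a cuspidal
cubic as a component. Note also that the theorem factors the varieties of
correlations. It does not assert that the state space $V$ factors.
\end{unremark}

\section{Homogeneity}\label{sec:hom}

From now on the model is reconnectable. A \emph{diagram} is a network with no
vertices or loops. Every diagram in $X(N,N)$ is a product of copies of $U$ placed on
adjacent strands. Given two diagrams, concatenate their words and let each letter
range over a component containing $1_2$ and $U$. This produces an irreducible subset
of $X(N,N)$ containing both.

\begin{lemma}\label{lem:sectors}
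A nonzero $y\in X(n,0)$ vanishes identically on all but one component of $X(0,n)$.
Each component $Z$ of $X(0,n)$ pairs nontrivially with exactly one component
$Z^\vee$ of $X(n,0)$, and their spans are dual spaces. The spans of the components
of $X(0,n)$ are linearly independent.
\end{lemma}

\begin{proof}
Since $y$ is not null it is nonzero on some component. Suppose it is nonzero on both
$Z$ and $Z'$. Let $\hat y\in X(0,n)$ be $y$ rotated by a half turn, and let
$S\subseteq X(2n,2n)$ be an irreducible set containing $1_{2n}$ and $U_n$. Consider
$$Z\times Z'\times S\to X(0,n),\qquad
(z,z',s)\mapsto(1_n\ot c_n^\top)(s\ot1_n)(z\ot\hat y\ot z').$$
At $s=1_{2n}$ its value is $(yz')z$, and at $s=U_n$ its value is $(yz)z'$. The closure
of the image is irreducible and contains $Z$ and $Z'$. Hence $Z=Z'$.

Apply this to a generic point of each component of $X(n,0)$, and then exchange top
and bottom. We get a bijection $Z\mapsto Z^\vee$ for which the pairing is block
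diagonal. The pairing between $A(n,0)$ and $A(0,n)$ is perfect, and the remaining
statements follow.
\end{proof}

After bending, the lemma applies to $X(n,n)$ with the pairing $\tr(ab)$. Let $M_n$
be the component containing $1_n$. It is its own dual, since $\tr1_n\ne0$.
Therefore \emph{every element of $X(n,n)$ with nonzero trace lies in $M_n$}. In
particular all diagrams do. By irreducibility, $M_nM_n\subseteq M_n$ and
$M_m\ot M_n\subseteq M_{m+n}$.

Let $B_n$ be the algebra spanned by $M_n$ and put
$$G_n=M_n\cap B_n^\times,\qquad H_n=G_n/\C^\times,\qquad Y_n=\PP(M_n).$$
A closed submonoid of an algebraic group is a subgroup, so $G_n$ is a connected
algebraic group, open and dense in $M_n$.

The algebra $B_n$ is semisimple. Indeed, let $a$ be in its radical and $b\in B_n$.
All high powers of a matrix representing $ab$ have trace zero, so this matrix is
nilpotent and $\tr(ab)=0$. The trace form on $B_n$ is nondegenerate by
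Lemma~\ref{lem:sectors}, so $a=0$. Since $G_n$ spans $B_n$, it has a faithful
completely reducible representation. Hence $G_n$ and $H_n$ are reductive.

By a \emph{flag variety} we mean a projective variety that is homogeneous under a
connected linear algebraic group.

\begin{prop}\label{prop:hom}
For each component $Z$ of $X(0,n)$, the group $G_n$ acts irreducibly on the span of
$Z$ and transitively on $\PP(Z)$. In particular $Y_n$ is a flag variety of
$G_{2n}$.
\end{prop}

\begin{proof}
The set $M_nZ$ is irreducible and contains $Z$, so it equals $Z$. The set
$\{zy: z\in Z,\ y\in Z^\vee\}$ is irreducible and has an element of nonzero trace,
so it lies in $M_n$. Let $v\neq0$ be in the span of $Z$, and choose $y\in Z^\vee$ with
$yv=1$. Then $z=(zy)v$ for every $z\in Z$, so $Z$ is contained in the closure of
$G_nv$. This proves irreducibility. It also shows that every orbit in $\PP(Z)$ is
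dense. Some orbit is closed, so there is only one. Finally, bending identifies
$M_n$ with a component of $X(0,2n)$.
\end{proof}

Under the last identification, left and right multiplication by $g$ and $h$ in $G_n$
is the action of $g\ot\hat h\in G_{2n}$, where $\hat h$ is $h$ rotated by a half turn.

\section{Homogeneous compactifications of groups}\label{sec:comp}

In this section we fix $n$ and drop it from the notation. Thus $Y$ is a flag
variety, and also an $H\times H$-equivariant compactification of the connected
reductive group $H$. We list all such pairs. For semisimple groups and Picard number
one, compare Ruzzi's classification of symmetric varieties~\cite{Ruz}.

\subsection{Basic pairs}

There are two families of examples. First, if $B'$ is a semisimple algebra then
$\PP(B')$ compactifies $B'^\times/\C^\times$. The closure of a maximal torus is a
projective space $\PP^a$.

Second, let $E$ be a vector space with no form, a nondegenerate quadratic form, or a
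symplectic form. We call these cases unitary, orthogonal and symplectic, and let $G(E)$ be
$\GL(E)$, $\SO(E)$ or $\Symp(E)$. Let $Y(E)$ be the closure of the set of graphs
$\{(v,gv):v\in E\}$, $g\in G(E)$, among the subspaces of $E\oplus E$. In the unitary case it is
the whole Grassmannian. Otherwise it is a connected component of the variety of maximal
isotropic subspaces for the difference of the two forms. The closure of a maximal torus is
$(\PP^1)^\rho$, where $\rho$ is the rank.

Call these pairs \emph{basic} when they have positive dimension. They have Picard
group $\Z$. A basic pair is \emph{simplicial} if it is in the first family with
$a\ge2$. Every other basic pair is in the second family, because the two algebras
with $a=1$ give $\GL_1$ and $\SO_3$.

A cocharacter $\lambda$ extends to a map from $\PP^1$ to the compactification. Its
\emph{degree} is the degree of the pullback of $\OO(1)$. Writing
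$\lambda=\sum\lambda_jv_j$ in terms of the coordinate cocharacters $v_j$, the degree is
\begin{equation}\label{eq:deg}
\max_j\lambda_j-\min_j\lambda_j,\qquad \sum_j|\lambda_j|,\qquad 2\sum_j|\lambda_j|
\end{equation}
for the first family, for unitary or orthogonal $E$, and for symplectic $E$,
respectively.

We use the following three facts.
\begin{enumerate}[(a)]
\item If $S$ is a torus in a connected reductive group, then each connected component of
its fixed locus on a flag variety is one orbit of the centralizer of $S$. (Comparing
tangent spaces shows that these orbits are open in the fixed locus.)
\item Given a faithful projective representation $R$ of $H$, the normalization of the
closure of $H$ in $\PP(\operatorname{End}R)$ depends only on the weight polytope of
$R$, up to dilation and Weyl-invariant translation. See~\cite[\S9]{Tim} or
\cite[\S2]{AB}.
\item Every idempotent in an irreducible linear algebraic monoid lies in the closure
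of a maximal torus of the unit group~\cite[Chapter~6]{Put}. Hence it is
$\lim_{t\to0}\lambda(t)$ for a cocharacter $\lambda$.
\end{enumerate}

\begin{prop}\label{prop:basic}
The pair $(H,Y)$ is a product of basic pairs $(H^i,Y^i)$.
\end{prop}

\begin{proof}
Let $T$ be a maximal torus of $H$, acting on $Y$ by conjugation. Its fixed points in
the open set $H$ are the points of $T$. By (a), the closure $\overline T$ is a component
of the fixed locus and is a flag variety. Since $T$ acts faithfully on $\overline T$ by
multiplication, $\dim\overline T$ is at most the rank of the automorphism group of
$\overline T$. A nontrivial flag variety of a simple group has dimension at least the
rank, with equality only for $\PP^a$ and $\mathrm{PGL}_{a+1}$. So $\overline T$ is, as a
toric variety, a product of projective spaces.

The primitive ray vectors of its fan are thus divided into blocks
$\{v_0,\dots,v_a\}$. The cocharacter lattice is generated by these vectors, subject only
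to each block having sum zero. The Weyl group $W$ acts on the fan and permutes the
blocks. If $s\in W$ is the reflection in a root $\alpha$ then $s-1$ has rank one, and
$v-s(v)=\alpha(v)\alpha^\vee$. This leaves three possibilities, in each of which
the rays not mentioned are fixed.
\begin{enumerate}[(1)]
\item It exchanges two vectors $v,v'$ in a block of size at least three. Then
$\alpha^\vee=\pm(v-v')$, as $v-v'$ is primitive.
\item It exchanges two blocks $\{\pm v\}$ and $\{\pm v'\}$, sending $v$ to $v'$. Again
$\alpha^\vee=\pm(v-v')$.
\item It negates a block $\{\pm v\}$. Then $\alpha^\vee$ is $\pm v$ or $\pm2v$.
\end{enumerate}
Group the blocks into $W$-orbits. Both the root datum and the fan split as products
over these orbits.

For a block of size at least three, the transpositions in $W$ partition the block. The root
datum and fan are those of $\PP(B')$, where $B'$ has one matrix algebra for each
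part. For an orbit of $\rho$ blocks of size two, choose signs along a spanning tree of
exchanges, so that $W$ contains all permutations of $v_1,\dots,v_\rho$. The coroots
include all $v_j-v_l$. Either there are no others, or all $\pm(v_j+v_l)$ occur, possibly
together with all $\pm v_j$ or all $\pm2v_j$. We get $\GL_\rho$, $\SO_{2\rho}$,
$\Symp_{2\rho}$ or $\SO_{2\rho+1}$, with the fan of $Y(E)$.

Hence $H$ is a product of basic groups, and the product $Y'$ of their compactifications
has the same torus closure as $Y$. The weight polytope of $Y$ is a product of dilated
simplices, with the same dilation throughout each $W$-orbit of blocks. Twice this
polytope is, up to translation, the weight polytope of a Segre--Veronese embedding of
$Y'$. Both varieties are smooth, so $Y\cong Y'$ by (b).
\end{proof}

Write $\OO_i$ for the pullback of $\OO(1)$ from $Y^i$. These classes form a basis of
$\Pic Y$. They are the minimal generators of the monoid of nef classes, so they depend only
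on the variety $Y$. We call them the \emph{generators}. A morphism from a projective
variety to $Y^i$ is constant on every connected closed subvariety on which the pullback of
$\OO(1)$ is trivial.

\subsection{Corners}

Let $e\in M$ be a nonzero idempotent, and write $e=\lim_{t\to0}\lambda(t)$ as in (c).
We call $\PP(eMe)$ the \emph{corner} of $e$. If $Y^i=Y(E)$, let $E_+,E_0,E_-$ be the
sums of the positive, zero and negative weight spaces of $\lambda$ on $E$.

\begin{lemma}\label{lem:corner}
The corner of $e$ is a product of subvarieties of the $Y^i$. In a factor $\PP(B')$ the
subvariety is $\PP(e'B'e')$ for an idempotent $e'$, and in a factor $Y(E)$ it is a copy of
$Y(E_0)$.

If the corner is a point, the left orbit $He\subseteq Y$ is also a product. In
$\PP(B')$ it is a linear subspace. In $Y(E)$ it is the orbit of $E_-$ under $G(E)$,
and $E_-$ is maximal isotropic if $E$ has a form.

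On each of these subvarieties that is not a point, $\OO(1)$ restricts to $\OO(1)$.
\end{lemma}

\begin{proof}
Let $C$ be the centralizer of $\lambda$ in $G$. A generic element of $G$ is $ugu'$, where
$g\in C$ and both $\lambda(t)u\lambda(t)^{-1}$ and $\lambda(t)^{-1}u'\lambda(t)$ tend to
$1$. Then $eu=e=u'e$, so $e(ugu')e=ge$. Thus the corner is the closure of $Ce$, which can
be computed in each factor separately. So can $He$.

In $\PP(B')$ the limit of $\lambda(t)$ is an idempotent $e'$ and we get $\PP(e'B'e')$. If
this is a point then $e'$ is primitive and its left orbit is $\PP(B'e')$. In $Y(E)$ the
limit is the subspace
$$(E_+\oplus0)+\{(v,v):v\in E_0\}+(0\oplus E_-).$$
The centralizer moves only the middle summand, and acts on it through $G(E_0)$. If the
corner is a point then $E_0=0$, or $E$ is orthogonal and $\dim E_0=1$. In both cases the left
stabilizer of the subspace is the stabilizer of $E_-$. Pl\"ucker bundles restrict to
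Pl\"ucker bundles, and in the orthogonal cases these are all $\OO(2)$.
\end{proof}

\section{The factors of a model}\label{sec:factors}

\subsection{Adding strands}

We now match the factors of $Y_n$ for different $n$. Let $f:B_m\to B_N$ be an injective
linear map with $f(M_m)\subseteq M_N$, and let $D,D'\in M_N$ be such that
$a\mapsto Df(a)D'$ is also injective. Then \emph{the two maps induce the same pullback
$\Pic Y_N\to\Pic Y_m$}. Indeed, the pairs $(g,g')$ for which $gf(a)g'$ is nonzero on all
of $Y_m$ form an open subset of the irreducible variety $M_N\times M_N$, so the two
morphisms lie in a connected family. We write $\sim$ for equality of pullbacks.

Let $\rot(s)=(c^\top\ot1_2)(1_1\ot s\ot1_1)(1_2\ot c)$ be the quarter turn of $s\in M_2$.
It sends $1_2$ to $U$, so it is an automorphism of $M_2$. As maps of $a\in M_n$ and
$s\in M_2$ we have
\begin{gather}
1_2\ot a\ \sim\ a\ot U\ \sim\ a\ot1_2,\label{eq:shift}\\
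1_1\ot s\ot1_1\ \sim\ \rot(s)\ot U,\label{eq:rot}\\
a\ot U_l\ \sim\ a\ot1_{2l},\qquad (a\ot1_n)U_n\ \sim\ a\ot1_n.\label{eq:bend}
\end{gather}
For the first relation in \eqref{eq:shift} take $D=(1_n\ot c)(c^\top\ot1_n)$ and
$D'=D^\top$. For \eqref{eq:rot} take the same $D$ with $n=2$, and $D'=1_2\ot U$. The
others are immediate. All remain true with further strands on the right.

\begin{lemma}\label{lem:gen}
For $n\ge1$, pullback along $a\mapsto a\ot1_2$ sends each generator of $\Pic Y_{n+2}$ to a
generator or to zero, and each generator of $\Pic Y_n$ is obtained exactly once. For $n\ge2$
no generator is sent to zero.
\end{lemma}

\begin{proof}
Let $e=1_n\ot U/q$. The map $b\mapsto(1_n\ot c^\top)b(1_n\ot c)$ sends $M_{n+2}$ into
$M_n$, by irreducibility. Hence $a\mapsto a\ot U$ is an isomorphism from $Y_n$ onto the corner of
$e$. The first statement follows from Lemma~\ref{lem:corner} and \eqref{eq:shift}.

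Suppose $n\ge2$ and a generator $\OO_i$ of $\Pic Y_N$, $N=n+2$, is sent to zero. By the first
statement $\OO_i$ is the pullback of a generator of $\Pic Y_{3N}$. Let $\pi$ be the
corresponding projection of $Y_{3N}$; on $H_{3N}$ it is a homomorphism. It is constant on the copy
of $Y_2$ on the first two strands. By \eqref{eq:shift} and \eqref{eq:rot} it is constant on the
copy of $Y_2$ on any two adjacent strands. So every diagram $D$ lies in the closure of
$\ker\pi$. We have $\pi(gbg')=\pi(b)$ for $g,g'\in\ker\pi$, and by continuity
\begin{equation}\label{eq:sandwich}
\pi(D)=1,\qquad \pi(DbD)=\pi(b)\quad\text{whenever }DbD\ne0.
\end{equation}
Take $D=U_N\ot1_N$ and $b=a\ot1_{2N}$ with $a\in M_N$ generic. Then $DbD=\tr(a)D$, so
$\pi(b)=1$. Thus $\pi$ is constant on $Y_N$, contradicting $\OO_i\neq0$.
\end{proof}

For $n\ge2$ let $P_n$ and $P_n'$ be the pullbacks $\Pic Y_{n+1}\to\Pic Y_n$ along
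$a\mapsto a\ot1_1$ and $a\mapsto1_1\ot a$. They are nonnegative integer matrices, and
$P_nP_{n+1}=P'_nP'_{n+1}$ is a permutation matrix for every $n\ge2$. So each of them is invertible
with nonnegative inverse, and is a permutation matrix.

Use the $P_n$ to label the generators of every $\Pic Y_n$ by one set $\{1,\dots,r\}$. We have
$r\ge1$, because the trace pairing shows that $1_2$ and $U$ are linearly independent. Our
embeddings are linear, so the hyperplane class is $\sum m_i\OO_i$ with $m_i\ge1$ independent of $n$.
Since $P_nP'_{n+1}=P'_nP_{n+1}$, all the $P_n'$ are the same permutation $\sigma$, and
$\sigma^2=1$.

It follows that $x\mapsto1_p\ot x\ot1_{n-m-p}$ is a product of injective homomorphisms
\begin{equation}\label{eq:hom}
H_m^{\sigma^pi}\longrightarrow H_n^i\qquad(m\ge2).
\end{equation}
They extend to closed embeddings of the compactifications that pull $\OO(1)$ back to $\OO(1)$.
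In particular they preserve the degrees of cocharacters.

Let $\lambda$ be a nontrivial cocharacter of $H_2^i$, of degree $d$. Then
$\lambda(t_1)\ot\dots\ot\lambda(t_l)$ extends to an equivariant map
\begin{equation}\label{eq:cube}
(\PP^1)^l\longrightarrow Y_{2l}^i
\end{equation}
which pulls $\OO(1)$ back to $\OO(d,\dots,d)$. This map is finite, so $H_n^i$ has rank at
least $\lfloor n/2\rfloor$.

\subsection{Linear factors}

Call $i$ \emph{linear} if $Y_n^i$ is simplicial for some $n$, and \emph{fermionic} otherwise.

\begin{lemma}\label{lem:linear}
If $i$ is linear then so is $\sigma i$, every $Y_n^i$ is of the form $\PP(B')$, and
$\dim Y_{2l}^i\ge2^l-1$.
\end{lemma}

\begin{proof}
In a simplicial pair $v_0$, $v_1$ and $v_0+v_1$ all have degree one. In $Y(E)$ the degree is
additive modulo two, by \eqref{eq:deg}. So if the source of \eqref{eq:hom} is simplicial then
so is the target. Hence $Y_n^i$ and $Y_n^{\sigma i}$ are simplicial for all large $n$. Smaller $n$
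are reached by taking corners. The $2^l$ torus-fixed points in \eqref{eq:cube} are sent to weight
vectors of distinct weights, and these are linearly independent.
\end{proof}

\subsection{Fermionic factors}

Fix a fermionic $i$. For $0\le a<b\le n$ with $b-a\ge2$, let $K_{ab}\subseteq H_n^i$ be the image
under \eqref{eq:hom} of the group acting on strands $a+1,\dots,b$.

\begin{theorem}\label{th:local}
There are a type (unitary, orthogonal or symplectic) and an integer $k\ge1$ such that for
every $n\ge2$
$$(H_n^i,Y_n^i)\cong(G(E),Y(E)),\qquad E=E_1\oplus\dots\oplus E_n,\qquad\dim E_j=k.$$
The sum is orthogonal if there is a form, and $K_{ab}=G(E_{a+1}\oplus\dots\oplus E_b)$,
acting trivially on the other summands.
\end{theorem}

\begin{proof}
Throughout, $j$ denotes $i$ or $\sigma i$. Each $H_n^j$ is of the form $G(E)$. For $n\ge6$ it has
rank at least three; we call $E$ its natural module and put $d_n^j=\dim E$.

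\emph{The type.} Consider a map \eqref{eq:hom} between two of these groups, with $m\ge6$. A group is symplectic
exactly when all its degrees are even. So if the target is symplectic then so is the source.
If both or neither are symplectic then the coordinate cocharacters, having minimal degree, are
sent to distinct coordinate cocharacters up to sign. If the target is then unitary, its natural
module has exactly one weight from each opposite pair of coordinate characters of the source. For an
orthogonal source such a set of weights is not Weyl-invariant. Hence the type can only move forward in the
list symplectic, unitary, orthogonal. Choose $n_0\ge6$ so that all $H_n^j$ with $n\ge n_0$ have the
same type.

For a map between two such groups, the same computation of weights, with Weyl invariance, shows that
the natural module of the target is the sum of a trivial module and one copy $E'$ of the natural
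module of the source or its dual. So the image is $G(E')$.

\emph{The dimension for large $n$.} Let $m,n\ge n_0$. The groups on the first $m$ and last $n$ strands
have commuting images $G(E')$ and $G(E'')$ in $H_{m+n}^j$. The second acts on $E'$ by scalars and on
$E''$ irreducibly, so $E'\cap E''=0$. Thus $\delta_n=d_n^i+d_n^{\sigma i}$ satisfies
$\delta_{m+n}\ge\delta_m+\delta_n$.

For the opposite inequality we bend. The corner of $U_n/q^n$ is a point. By
Proposition~\ref{prop:hom}, $a\mapsto(a\ot1_n)U_n$ is an isomorphism from $Y_n$ onto the left orbit of
$U_n$ in $Y_{2n}$. By \eqref{eq:bend} it takes $Y_n^j$ onto the $j$th factor of this orbit, which is
described in Lemma~\ref{lem:corner}. In the unitary case $\Gr(d_n^j,2d_n^j)$ is therefore a Grassmannian of
subspaces of a space of dimension $d^j_{2n}$, and comparing canonical classes gives $d_{2n}^j=2d_n^j$. In
the other cases, comparing dimensions of isotropic Grassmannians gives $d_{2n}^j\le2d_n^j$.

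It follows that $\delta_{2n}=2\delta_n$ and $d_{2n}^j=2d_n^j$. By superadditivity $\delta_n/n$ has a limit,
and by doubling it equals this limit for every $n\ge n_0$. Call the limit $2k$. Adding a strand on either side
gives $2d_{n+1}^j\ge\delta_n$ for both values of $j$, so $d_n^j/n\to k$. By doubling again,
$$d_n^j=kn\qquad(n\ge n_0).$$
In particular $k$ is a positive integer.

\emph{The dimension for all $n$.} Let $m\ge2$ and $2l\ge n_0$. Write $U_l/q^l=\lim\lambda(t)$. Its corner
is a point and $2kl$ is even, so $\lambda$ has no zero weight on the natural modules of $H_{2l}^i$ and
$H_{2l}^{\sigma i}$. Hence the zero weight space of $1_m\ot\lambda$ on the natural module of $H_{m+2l}^j$ has
dimension $km$. As in Lemma~\ref{lem:gen}, the corner of $1_m\ot U_l/q^l$ is $Y_m$. By \eqref{eq:bend} and
Lemma~\ref{lem:corner},
\begin{equation}\label{eq:dim}
\dim H_m^j=\dim G(\C^{km}).
\end{equation}

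\emph{The summands.} Given $n$, work in $H_N^i$ with $N=n+n_0$. For $0\le a\le n$ we have $K_{aN}=G(F_a)$,
where $F_0\supset F_1\supset\cdots$ and $\dim F_a=k(N-a)$. Let $E_a$ be the space of vectors in $F_{a-1}$
fixed by $K_{aN}$. Then $F_{a-1}=E_a\oplus F_a$.

For $b\le n$ the group $K_{ab}$ lies in $G(F_a)$ and commutes with $G(F_b)$. So it preserves
$E_{a+1}\oplus\dots\oplus E_b$ and acts on $F_b$ by scalars. These scalars are trivial. If there is a form,
this is because $K_{ab}$ is connected. In the unitary case it is because the cocharacter lattice of $K_{ab}$ is
spanned by elements of degree at most two, while $\dim F_b>2$. Thus
$K_{ab}\subseteq G(E_{a+1}\oplus\dots\oplus E_b)$, and equality holds by \eqref{eq:dim}. Finally $H_n^i$ and
$Y_n^i$ are isomorphic to $K_{0n}$ and its closure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The direct sum is Lemma~\ref{lem:sectors}. Given $Z$, choose $z_0\in Z$ and $y\in Z^\vee$ with $yz_0=1$.
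Then $e=z_0y$ is an idempotent of $M_n$ whose corner is a point. By Proposition~\ref{prop:hom} the linear map
$z\mapsto zy$ identifies $\PP(Z)$ with $H_ne$. Lemmas~\ref{lem:corner} and~\ref{lem:linear} and
Theorem~\ref{th:local} give the stated product, with hyperplane class $\OO(m_1,\dots,m_r)$.

The variety $\PP(Z)$ is the closed orbit in an irreducible representation. So the linear system is complete,
by the Borel--Weil theorem, and the ideal of $Z$ in its span is generated by quadrics, by a theorem of Kostant
(see~\cite[\S3.5]{BK}). These quadrics, and the products of coordinates from two different spans, generate the
ideal of $X(0,n)$.
\end{proof}

\section{Rhombus tilings and the star-triangle relation}

A rhombus tiling of the regular $2n$-gon has a dual network, with one four-valent vertex for each of its $\binom n2$
tiles. Read from one side of the polygon to the other, this network is a reduced word for the longest
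permutation in $S_n$; see~\cite{Eln}. Let $K_p\subseteq H_n$ be the copy of $H_2$ on strands $p$ and
$p+1$. We say that the model has a \emph{generic star-triangle relation} if $K_1K_2K_1$ and $K_2K_1K_2$ have the
same closure in $H_3$. This is stronger than the usual Yang--Baxter equation, which concerns special triples of
weights.

\begin{theorem}\label{th:tilings}
For a reconnectable model the following are equivalent.
\begin{enumerate}[(i)]
\item Every factor is fermionic.
\item For $n\ge2$, the dimension of $Y_n$ is a quadratic polynomial in $n$.
\item For some $l$, the dimension of $Y_{2l}$ is less than $2^l-1$.
\item For every $n\ge2$ and every rhombus tiling of the $2n$-gon, the networks obtained by putting an element
of $M_2$ on each tile are dense in $M_n$.
\end{enumerate}
If all tensors of the model have degree four and lie in $M_2$, these are also equivalent to
\begin{enumerate}
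\item[(v)] The model has a generic star-triangle relation.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem~\ref{th:local} gives $(i)\Rightarrow(ii)$, and Lemma~\ref{lem:linear} gives $(iii)\Rightarrow(i)$. Each of
$(ii)$ and $(iv)$ implies $(iii)$, and the case $n=3$ of $(iv)$ implies $(v)$.

$(i)\Rightarrow(iv)$: We may work in one factor. Choose $w_p\in G(E_p\oplus E_{p+1})$ exchanging the two
summands. Let $p_1,p_2,\dots$ be the reduced word, and differentiate the product map
$K_{p_1}\times K_{p_2}\times\cdots\to G(E)$ at $(w_{p_1},w_{p_2},\dots)$. Every two strands cross once. So the
image of the differential, translated to the identity, is the sum over $a<b$ of the Lie algebras of
$G(E_a\oplus E_b)$. This is the Lie algebra of $G(E)$.

$(v)\Rightarrow(iii)$: Let $L_n\subseteq M_n$ be the closed monoid generated by the copies of $M_2$ on adjacent
strands. Up to closure, products of the $K_p$ satisfy $K_pK_p=K_p$, commutation at a distance, and the braid
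relation. Hence the product along any reduced word of the longest permutation is dense in $\PP(L_n)$, and
$\dim L_n=O(n^2)$.

One such word uses the letter $n-1$ only once. Joining the two ends of the last strand sends $M_2$ into $M_1$, so it
sends $L_n$ into $L_{n-1}$ for $n\ge3$. Now let $a$ be any network with $n$ edges on each side. Slice it into vertices,
cups and caps, and pad the slices on the right to a common width. This writes a nonzero multiple of
$a\ot U^{\ot l}$, for large $l$, as a product of diagrams and vertices, so it lies in $L_{n+2l}$. Closing the last $2l$
strands gives $a\in L_n$. Thus $M_n=L_n$.
\end{proof}

\section{Parity, crossings and spin models}

In this section we use that traces of idempotents are integers. Null elements form a nil ideal, so they act as zero
on the composition factors of $V^{\ot n}$ under the algebra of transfer matrices. The sum of these factors is a faithful
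$B_n$-module with character $\tr$.

Let $T$ be a maximal torus of $H_n$ and write $\overline T=\prod_j\PP^{a_j}$, with hyperplane class
$\OO(\mu_1,\mu_2,\dots)$. We use torus-invariant coordinate hyperplanes, and scale all coordinates to equal $1$ at the
identity. Monomials of multidegree $\mu$ are then distinct characters of the maximal torus of $G_n$.

\begin{lemma}\label{lem:trace}
If $M_n$ contains an idempotent of trace one, then on $\overline T$
$$\tr=\prod_j\ell_j^{\mu_j},$$
where $\ell_j$ is a linear form on $\PP^{a_j}$ with positive integer coefficients. If $n=4$, each $\PP^1$ belonging
to a fermionic factor has $\ell_j=x_0+x_1$.
\end{lemma}

\begin{proof}
The trace is the pairing with $c_n^\top$. By Proposition~\ref{prop:hom}, turned upside down, its line has a projective
orbit under $G_{2n}$. It is fixed by the torus $S\subseteq G_{2n}$ that acts on $Y_n$ as conjugation by $T$. By fact (a) of
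Section~\ref{sec:comp}, it is an eigenvector for a Borel subgroup of the centralizer of $S$. This centralizer is transitive
on $\overline T$. By Borel--Weil, a Borel subgroup has only one line of eigenvectors among the sections of $\OO(\mu)$, namely
the product of powers of its invariant hyperplanes. So the trace factors as stated, with complex coefficients.

The coefficients of the product are weight multiplicities. Those at the torus-fixed points are traces of nonzero idempotents, so
they are positive. The given idempotent is conjugate to a fixed point, where the coefficient is $1$. Normalize each $\ell_j$ to
have coefficient $1$ at this point. For any other coefficient $\gamma$ of $\ell_j$, the number $\mu_j\gamma$ is a nonnegative
integer and $\gamma^{\mu_j}$ is a positive integer. So $\gamma$ is a positive integer.

For $n=4$ take the idempotent $U_2/q^2$. In a fermionic factor $i$ let $t_j$ be affine coordinates vanishing at the
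corresponding fixed point, so that $\ell_j=1+\gamma_jt_j$. Some reflection moves this point. In the orthogonal and symplectic
cases this is because the rank is at least two. In the unitary case it is because its left orbit is $Y_2^i$, so that $E_+$ and
$E_-$ are both nonzero. Such a reflection sends some $t_j$ to some $1/t_{j'}$. The divisor of the trace is Weyl-invariant, so
$\gamma_j\gamma_{j'}=1$ and $\gamma_j=1$. The Weyl group is transitive on the coordinates up to inversion, so all $\gamma_j$ equal $1$.
\end{proof}

Allowing nonplanar graphs is the same as adding to the model the \emph{crossing} $v\ot w\mapsto w\ot v$.

\begin{theorem}\label{th:none}
A reconnectable model has no fermionic factor if $q$ is odd, or if $X(2,2)$ contains the crossing. In either case every
component of $\PP(X(0,n))$, $n\ge2$, is a Segre--Veronese variety, and $\dim Y_{2l}\ge2^l-1$.
\end{theorem}

\begin{proof}
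Suppose $i$ is fermionic. Evaluating Lemma~\ref{lem:trace} at $1_4$ shows that $q^4$ is even.

The lemma also shows that the trace vanishes at every element of $T$ whose $i$th coordinate has the eigenvalue $-1$ on $E$.
If the crossing is present then, having nonzero trace, it lies in $M_2$, and we get a homomorphism $S_4\to H_4$. A transposition
lies in a maximal torus and has nonzero trace. Its $i$th coordinate is then an involution without the eigenvalue $-1$, so it is
trivial. Hence $S_4$ maps trivially to $H_4^i$. But $K_{02}$ and $K_{24}$ are conjugate by a permutation, so they coincide.
This contradicts Theorem~\ref{th:local}.

The last statement follows from Theorem~\ref{th:main} and Lemma~\ref{lem:linear}.
\end{proof}

\begin{theorem}\label{th:prime}
In a positive spin model whose number of states is an odd prime, $X(0,n)$ is a linear subspace of $V^{\ot n}$ for every $n\ge2$.
That is, every homogeneous identity among the boundary partition functions of planar graphs is a consequence of linear ones.
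\end{theorem}

\begin{proof}
Let $u$ be the all-ones vector, so that $J=uu^\top\in M_1$ by Lemma~\ref{lem:spin}. Every vector of boundary partition functions
pairs positively with $u^{\ot n}$. By Lemma~\ref{lem:sectors}, $X(0,n)$ is irreducible.

We claim that no $\OO_i$ is trivial on $Y_1$. The matrix $D=(1_1\ot u)(u^\top\ot1_1)$ has trace $q$, so $D$ and $D^\top$ are in
$M_2$, and $D(1_1\ot a)D^\top=q\,a\ot J$. Hence $1_1\ot a\sim a\ot1_1$. If $\OO_i$ were trivial on $Y_1$, then $J\ot J$ would
lie in the closure of the kernel of $H_2\to H_2^i$. For generic $s\in M_2$, the product $(J\ot J)s(J\ot J)$ is a nonzero
multiple of $J\ot J$. As in \eqref{eq:sandwich}, $H_2^i$ would be trivial. This proves the claim.

By Lemma~\ref{lem:gen}, $Y_1$ has $r$ factors with multiplicities $m_1,\dots,m_r$. Apply Lemma~\ref{lem:trace} with the
idempotent $J/q$ and evaluate at the identity. This expresses $q$ as a product of at least $m_1+\dots+m_r$ integers greater than
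one. Since $q$ is prime, $r=m_1=1$. The single factor is linear by Theorem~\ref{th:none}. So $\PP(X(0,n))$ is a projective
space embedded by $\OO(1)$.
\end{proof}

\end{document}
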